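# Streaming Pattern Matching in Nearly Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A streaming pattern matching algorithm keeps a short summary of a pattern of length $m$, reads a text of length $n$ once, and decides after every letter whether an occurrence has just ended. The algorithm of Porat and Porat (2009) uses $\mathcal O(\log m\log n)$ bits. To our knowledge, this bound has not been improved, and the lower bounds for unrestricted algorithms are only logarithmic. Even if each answer may be wrong with constant probability, the known algorithms take $\Theta(\log^2 m)$ bits, because they store about $\log m$ positions and fingerprints.

We show that minimizers can replace the stored positions. Over an alphabet of size $m^{\mathcal O(1)}$, our algorithm uses $\mathcal O(\log m\,(\log\log m+\log\frac1\delta))$ bits, never misses an occurrence, and reports each other position with probability at most $\delta$. This determines the bounded-error space complexity up to a factor of $\log\log m$. We also prove a lower bound of $\Omega(\log m+\sqrt{\log m}\,\log\frac1\delta)$ bits. In the classic setting, where all answers must be correct simultaneously, we obtain $\Omega(\sqrt{\log m}\,\log n)$ bits for $m^2\le n\le 2^{\sqrt m}$. Hence a constant number of machine words does not suffice. In that setting a gap of $\sqrt{\log m}$ remains.

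## 1 Introduction

Many texts are searched while they are being produced and are never stored. Network traffic, system logs and sensor readings are typical examples. A monitor for such a text sees each letter once and must signal a match immediately.

Two measures describe the quality of a monitor: **(i)** the number of bits it keeps between letters, including all it knows about the pattern (the *space*); and **(ii)** the probability of a wrong answer (the *error*). Without error, the space must be linear in the pattern length. Porat and Porat [14] discovered that a small error reduces it exponentially. We ask how far this reduction goes.

### 1.1 Our Model and Motivation

**Streaming Pattern Matching.** A pattern $P$ of length $m$ is preprocessed and then discarded. A text $T$ of length $n$ arrives one letter at a time. After letter $t$, the algorithm must say whether $P$ is a suffix of $T[1..t]$. It has *error* $\delta$ if each single answer is wrong with probability at most $\delta$. It is *globally correct* if, with probability at least $2/3$, none of its $n$ answers is wrong.

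**State of the Art.** The algorithm of [14] uses $\mathcal O(\log m)$ words of $\mathcal O(\log n)$ bits. Later work simplified it [4] and made it real-time [2], within the same space. Run on overlapping windows of the text, these algorithms achieve error $\delta$ with $\mathcal O(\log m\log\frac m\delta)$ bits. Ergün, Jowhari and Sağlam [4] proved a matching bound for the restricted class of *filtering* algorithms. For unrestricted algorithms, we know of no lower bound exceeding a constant number of words.

**Our Motivation.** Two questions are thus open. Can a bounded-error algorithm use substantially fewer than $\log^2 m$ bits? Can a globally correct algorithm use $\mathcal O(1)$ words?

Shorter fingerprints do not answer the first question. The known algorithms also record where the partial matches start. These positions encode the periods of a string, and strings of length $m$ have $2^{\Theta(\log^2 m)}$ different sets of periods [6]. We must therefore align the pattern with the text without recording positions.

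### 1.2 Our Techniques and Results

We borrow content-based sampling from the index for uncertain strings of Gabory, Liu, Loukides, Pissis and Zuba [5]. It keeps only the positions sampled by *minimizers* [15, 17]. The sample depends on content alone, so a pattern and its occurrences select the same positions. A query splits the pattern at its leftmost minimizer and matches the two sides separately.

We sample a stream recursively, with a similar split of the pattern. The side to the left of the first sampled position is reduced to one bit. The side to the right becomes a pattern of at most half the length. Our contributions are as follows.

1. We give a reduction that halves the pattern (Theorem 5). The fragments between sampled positions are sorted, so they have fingerprints of $\mathcal O(\log\log m+\log\frac1\delta)$ bits that need no positions.

2. We run all levels of the reduction in one pass (Theorem 6). Each level needs one exact counter, but the product of the counter ranges is at most $m+1$. For constant $\delta$, the space is $\mathcal O(\log m\log\log m)$ bits. This answers the first question positively.

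3. We prove that small error has a superlogarithmic cost (Theorems 8 and 9). This answers the second question negatively.

The table gives the space in bits, for alphabets of size $m^{\mathcal O(1)}$.

| Guarantee | Earlier upper bound | Our upper bound | Our lower bound |
|---|---|---|---|
| error $1/3$ | $\mathcal O(\log^2 m)$ | $\mathcal O(\log m\log\log m)$ | $\Omega(\log m)$ (folklore) |
| error $\delta$ | $\mathcal O(\log m\log\frac m\delta)$ | $\mathcal O(\log m\log\frac{\log m}{\delta})$ | $\Omega(\log m+\sqrt{\log m}\log\frac1\delta)$ |
| globally correct | $\mathcal O(\log m\log n)$ | the same | $\Omega(\sqrt{\log m}\log n)$ |

### 1.3 Paper Organization

Section 2 fixes the notation. Section 3 describes the reduction, and Section 4 turns it into a streaming algorithm. Section 5 proves the lower bounds. Section 6 reviews related work, and Section 7 discusses what remains open.

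## 2 Preliminaries and Problem Definition

**Strings.** We write $S[i..j]$ for a fragment of a string $S$ and $\varepsilon$ for the empty string. The input alphabet is $\{0,\dots,\sigma-1\}$. Logarithms are binary, and $m\ge4$.

**Marked Strings.** Fix an integer $w$. A *token* is a triple $x=(a,b,f)$ with $0\le a,b<2^w$ and $f\in\{0,1\}$. The $2w$-bit integer with digits $a,b$ is its *name*, and $f$ is its *mark*. The token is *marked* if $f=1$.

A *marked string* is a string of tokens together with an *initial mark*. The mark *preceding* a position is the mark of the previous token, or the initial mark if there is no previous token. Patterns always have initial mark $1$.

**Definition 1.** A pattern $Q$ *ends* a marked string $X$ if $Q$ is a suffix of $X$ and the mark preceding this suffix is $1$. The empty pattern ends $X$ if the last mark of $X$ is $1$.

**Sampling.** Fix a total order on tokens. The *minimizer* of a window is the position of its leftmost smallest token. We use windows of length two. Position $j\ge2$ of $X$ is an *anchor* if it is the minimizer of $X[j-1..j]$, that is, if $X[j]<X[j-1]$. Cutting $X$ before each anchor splits it into *blocks*. These are its maximal nondecreasing fragments.

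**Information.** We use the standard properties of entropy $H$, mutual information $I$ and relative entropy $D$ [3]. For distributions $\mu_1,\mu_0$ and an event $E$, data processing gives
$$D(\mu_1\Vert\mu_0)\ \ge\ \mu_1(E)\log\frac1{\mu_0(E)}-1.\tag{1}$$
We also need one result from communication complexity.

**Theorem 1** ([12]). *Suppose Alice holds $x\in[0,m)$ and Bob holds $y\in[0,m)$. Any one-way protocol with public coins that decides whether $x\ge y$, with error at most $1/3$, sends $\Omega(\log m)$ bits.*

**Problem Definition.** An algorithm with space $S$ maps $P$ to an $S$-bit state. For each text letter, it updates the state and outputs an answer. The pattern and the text are chosen independently of the random coins. Our upper bound counts the random seeds and all working memory. Our lower bounds hold even if the coins, the current text position and all computation are free.

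## 3 The New Reduction: Minimizer-based Halving

In this section, $Q$ is a nonempty pattern of at most $m$ tokens, and $X$ is a marked string of at most $2m$ tokens. We assume $2^w\ge10\log(2m)$.

**Main Idea.** Inside an occurrence, $Q$ and $X$ have the same anchors. Every block of $Q$ except the first is therefore a whole block of $X$, and we can replace it by a fingerprint (Lemma 2). The first block of $Q$ may be only a suffix of a block of $X$. We test for it separately and record the outcome in the mark of the new token (Lemma 3). The test uses a counter, whose range we charge to the marks that disappear (Lemma 4).

**Choosing the Order.** Consider the lexicographic order on tokens and its reverse. A position $j\ge2$ of $Q$ is an anchor in at most one of the two. We use the order that gives $Q$ fewer anchors, and we apply it to both $Q$ and $X$. Let $B_0,B_1,\dots,B_r$ be the blocks of $Q$. Then
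$$r\le\frac{|Q|-1}{2}.\tag{2}$$

**Fingerprints of Blocks.** Choose a prime $p$ uniformly from the primes in $(2^{2w-1},2^{2w})$. Choose $\alpha,\beta,\gamma$ independently and uniformly from $\mathbb Z_p$. For a token string $U$, define
$$\varphi(U)=\sum_{(a,b,f)\text{ in }U}\alpha^a\beta^b\gamma^f \bmod p,$$
where the sum counts multiplicities. The value $\varphi(U)$ is a valid name.

**Lemma 2.** *If $U\ne V$ are nondecreasing token strings of length at most $2m$, then $\Pr[\varphi(U)=\varphi(V)]\le5\cdot2^{-w}$.*

*Proof.* A nondecreasing string is determined by its multiset of tokens. Viewed as an integer polynomial in $\alpha,\beta,\gamma$, the difference $\varphi(U)-\varphi(V)$ therefore has a nonzero coefficient. Its absolute value is at most $2m$, so it has at most $\log(2m)/(2w-1)$ prime divisors larger than $2^{2w-1}$.

For $N\ge2$, the interval $(N,2N)$ contains at least $N/(3\ln(2N))$ primes. So $p$ is drawn from at least $2^{2w-1}/(5w)$ primes. It divides the coefficient with probability at most $10\log(2m)/2^{2w}\le2^{-w}$.

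If it does not, the polynomial is nonzero over $\mathbb Z_p$ and has degree less than $2^{w+1}$. By the Schwartz–Zippel lemma, it vanishes with probability at most $2^{w+1}/p\le4\cdot2^{-w}$. ∎

**Detecting the First Block.** Let $y=Q[1]$. If $y$ is marked, let $c$ be the length of the maximal run of $y$ at the start of $Q$. If $y$ is unmarked, let $c=1$. Equal neighbors lie in the same block, so $B_0=y^cG$ for some nondecreasing string $G$.

Position $j$ of a block $B$ is a *trigger* if $B[j-c+1..j]=y^c$ and the mark preceding this fragment is $1$. If $B$ has a trigger, its *remainder* is the part of $B$ after its last trigger. Triggers and remainders do not depend on $\varphi$.

**Lemma 3.** *A block $B$ has a suffix equal to $B_0$ and preceded by mark $1$ if and only if $B$ has a trigger and its remainder equals $G$.*

*Proof.* The "if" direction is immediate from the definitions. Conversely, suppose that $B$ has such a suffix. The $c$th position of the suffix is a trigger. We show that no later position is one.

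A trigger holds the token $y$. Since $B_0$ is nondecreasing, its copies of $y$ form a prefix. If $y$ is marked, this prefix has length exactly $c$, so no later position holds $y$. If $y$ is unmarked, then $c=1$, and every later copy of $y$ is preceded by an unmarked $y$. ∎

**The Reduced Strings.** We assign to a block $B$ the token $\operatorname{tok}(B)$ with name $\varphi(B)$. This token is marked exactly when $B$ has a trigger and its remainder has fingerprint $\varphi(G)$. Note that $\operatorname{tok}(B)$ is determined by $B$ and the mark preceding $B$.

Let $D_1,\dots,D_s$ be the blocks of $X$. We define
$$X'=\operatorname{tok}(D_1)\cdots\operatorname{tok}(D_s),\qquad Q'=\operatorname{tok}(B_1)\cdots\operatorname{tok}(B_r).$$
The initial mark of $X'$ is $0$, and that of $Q'$ is $1$.

**Example 1.** Let all tokens be marked, and write them as digits. The pattern $Q=\texttt{112011212}$ has blocks $\texttt{112}$, $\texttt{0112}$ and $\texttt{12}$. Thus $y=\texttt1$, $c=2$ and $G=\texttt2$. The pattern $Q'$ consists of a marked token named $\varphi(\texttt{0112})$ and an unmarked token named $\varphi(\texttt{12})$.

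The string $X=\texttt{01112011212}$ has blocks $\texttt{01112}$, $\texttt{0112}$ and $\texttt{12}$. Its first block has triggers at positions 3 and 4, and remainder $\texttt2$. Its token is therefore marked, and $Q'$ ends $X'$.

Let $F(Q)$ be the number of marks equal to $1$ in $Q$, including the initial mark.

**Lemma 4.** *For every choice of $\varphi$, we have $c\cdot F(Q')\le F(Q)$.*

*Proof.* By Lemma 3, $\operatorname{tok}(B_0)$ is marked. So $F(Q')$ is the number of blocks of $Q$ whose token is marked, and each such block has a trigger.

If $y$ is marked, each of these blocks contains $c$ marked tokens, and the blocks are disjoint. If $y$ is unmarked, then $c=1$. Each of these blocks has a position preceded by mark $1$, and different positions are preceded by different marks. ∎

**Main Result.** The reduction preserves occurrences and rarely creates one.

**Theorem 5.** *If $Q$ ends $X$, then $Q'$ ends $X'$. If $Q$ does not end $X$, then $Q'$ ends $X'$ with probability at most $5\cdot2^{-w}$ over the choice of $\varphi$.*

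*Proof.* Suppose that $Q$ ends $X$. Whether a position is an anchor depends only on its token and the previous one. Hence the last $r$ blocks of $X$ are $B_1,\dots,B_r$. They are preceded by the same marks as in $Q$, so they receive the same tokens. The block $D_{s-r}$ has the suffix $B_0$, preceded by mark $1$. Its token is marked by Lemma 3. Thus $Q'$ ends $X'$.

Now suppose that $Q$ does not end $X$. The blocks do not depend on $\varphi$, and there are three cases.

- If $s\le r$, then $Q'$ cannot end $X'$, because the initial mark of $X'$ is $0$.
- If $s>r$ and $D_{s-r+j}\ne B_j$ for some $j\in[1,r]$, fix one such $j$. The two blocks must receive the same name, and Lemma 2 bounds the probability of this.
- Otherwise, $D_{s-r}$ has no suffix $B_0$ preceded by mark $1$, since $Q$ would then end $X$. By Lemma 3, this block either has no trigger or has a remainder different from $G$. Its token can be marked only if this remainder collides with $G$. Both strings are nondecreasing, so Lemma 2 applies. ∎

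## 4 Space-efficient Evaluation in the Stream

**Main Idea.** We repeat the reduction until the pattern is empty. Each level becomes a small *unit* that reads tokens and passes one token to the next unit whenever a block is complete. To answer, we close the unfinished blocks in a temporary copy of the units.

**Initialization.** Set $w=\lceil\log(10(\log m+2)/\delta)\rceil$. Draw a universal hash function $h$ from letters to names, with collision probability at most $2^{-2w}$. It can be described in $\mathcal O(\log\sigma+w)$ bits.

Let $Q_0$ be obtained from $P$ by replacing each letter $z$ with the marked token named $h(z)$. While $Q_i$ is nonempty, draw a fresh fingerprint function $\varphi_i$ and set $Q_{i+1}=Q_i'$. By (2), we have $|Q_{i+1}|+1\le(|Q_i|+1)/2$. We therefore reach an empty pattern $Q_L$ with $L\le\log(m+1)$.

For each level $i<L$, we keep the chosen order, the parameters of $\varphi_i$, the token $y_i$, the integer $c_i$ and the value $\varphi_i(G_i)$. The patterns themselves are discarded.

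Assume for now that the text has at most $2m$ letters. Let $X_0$ be the text read so far, encoded in the same way and with initial mark $1$. Let $X_{i+1}=X_i'$, where the reduction is the one defined by $Q_i$ and $\varphi_i$. Our answer will be "yes" exactly when the last mark of $X_L$ is $1$.

**Reading a Token.** We omit the level index. A unit stores:

- the previous token and the previous mark;
- the fingerprint $\Phi$ of the unfinished block;
- a bit $\theta$ that records whether this block has a trigger;
- the fingerprint $\Psi$ of its remainder, if $\theta=1$;
- a counter $\kappa\in[0,c]$.

At the start there is no previous token, the previous mark is the initial mark, and the other variables are $0$. To *close* the unfinished block, the unit sends the token named $\Phi$ to the next level. This token is marked if $\theta=1$ and $\Psi=\varphi(G)$. The unit then sets $\Phi$ and $\theta$ to $0$. An incoming token $x$ is processed as follows.

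1. If there is a previous token and $x$ is smaller, close the unfinished block.
2. Add $\varphi(x)$ to both $\Phi$ and $\Psi$, modulo $p$.
3. If $x=y$ and the previous mark is $1$, set $\kappa\gets\min(c,\kappa+1)$. Otherwise set $\kappa\gets0$.
4. If $\kappa=c$, set $\theta\gets1$ and $\Psi\gets0$.
5. Store $x$ as the previous token and its mark as the previous mark.

After Step 3, $\kappa=c$ holds exactly when each of the last $c$ tokens equals $y$ and is preceded by mark $1$. Since $y$ is marked or $c=1$, this is the definition of a trigger. The variables thus have their stated meanings, and closing a block $B$ sends $\operatorname{tok}(B)$. Level $L$ stores only the last mark it has received, initially $0$.

**Answering.** After each letter, we copy the state of all units. In the copy, for $i=0,1,\dots,L-1$ in this order, we close the unfinished block of unit $i$, if there is one. The token it sends is processed normally by the higher units. By induction, unit $i$ has received all of $X_i$ when its turn comes. At the end, level $L$ holds the last mark of $X_L$. We output this bit and discard the copy.

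**Long Texts.** We start a new instance of the units after every $m$ letters and drop each instance after $2m$ letters. At most two instances are active, and the older one gives the answer. It has read either the whole text so far or at least its last $m$ letters. Scheduling the instances takes one counter modulo $m$.

**Main Result.** We obtain the following algorithm.

**Theorem 6.** *For every $\delta\in(0,1/3]$, streaming pattern matching can be solved in*
$$\mathcal O\big(\log m\,(\log\log m+\log\tfrac1\delta)+\log\sigma\big)$$
*bits, for texts of any length. Every occurrence is reported, and each other position is reported with probability at most $\delta$. A letter is processed in time polynomial in $\log m$, $\log\frac1\delta$ and $\log\sigma$.*

*Proof.* Fix a text position, and let $E_i$ be the event that $Q_i$ ends $X_i$. The algorithm answers "yes" exactly when $E_L$ holds. If $P$ occurs here, then $E_0$ holds, and so does every $E_i$ by Theorem 5.

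Suppose that $P$ does not occur here. Then either the text is too short or some pair of aligned letters differs. Hence $\Pr[E_0]\le2^{-2w}$. If $E_L$ holds and $E_0$ does not, there is a level $i<L$ at which $E_i$ fails and $E_{i+1}$ holds.

The strings $Q_i$ and $X_i$ depend only on $h,\varphi_0,\dots,\varphi_{i-1}$. Conditioning on these and applying Theorem 5, each level contributes at most $5\cdot2^{-w}$. The total error is at most $(\log m+2)\cdot5\cdot2^{-w}\le\delta$.

Level $i$ takes $\mathcal O(w+\log c_i)$ bits. By Lemma 4,
$$\prod_{i<L}c_i\le\frac{F(Q_0)}{F(Q_L)}=m+1.$$
All levels together thus take $\mathcal O(Lw+\log m)$ bits. The second instance and the temporary copy cost a constant factor, and $h$ adds $\mathcal O(\log\sigma+w)$ bits.

A letter and its answer cause $\mathcal O(L^2)$ tokens to be processed. Each needs $\mathcal O(w)$ multiplications modulo a $2w$-bit prime. ∎

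## 5 A Lower Bound for Small Error

In this section the alphabet is binary and $m$ is sufficiently large.

**Main Idea.** We build a pattern from $q^2$ nested keys, where $q=\Theta(\sqrt{\log m})$, and group the keys into $q$ bands. A small state holds little information about some band. We then present a text made of nested keys, which can be extended to an occurrence at any level of this band. The algorithm cannot verify the keys of the band as they arrive, so it has to remember all $q$ of them (Lemma 7).

**The Hard Instances.** Let $q=\lfloor\sqrt{(\log m)/2}\rfloor$, and let $u$ be an integer with $32q\le u\le\sqrt m$. For a sequence $g=(g_1,\dots,g_{q^2})$ of $u$-bit *keys*, define the Zimin words
$$Z_0(g)=\varepsilon,\qquad Z_j(g)=Z_{j-1}(g)\,g_j\,Z_{j-1}(g).$$
The length of $Z_j(g)$ is $\ell_j=(2^j-1)u<m$. The word $Z_j(g)$ determines, and is determined by, the keys $g_{\le j}$. It is both a prefix and a suffix of $Z_b(g)$ for every $b\ge j$. The pattern $P(g)$ is $Z_{q^2}(g)$, padded with zeros to length $m$.

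We split $[1,q^2]$ into $q$ *bands* of $q$ consecutive indices. Let $b(j)$ be the last index in the band of $j$. For a second key sequence $z$, define the *probe*
$$T(z,g,j)=Z_{b(j)}(z)\cdot P(g)[\ell_j+1..m].$$
Its length is between $m$ and $2m$. Its last $m$ letters are $Z_j(z)\cdot P(g)[\ell_j+1..m]$. Hence the probe ends with $P(g)$ if and only if $z_{\le j}=g_{\le j}$.

For $e\in\{0,1\}$, a *random probe of type $(j,e)$* copies the first $j-1+e$ keys of $z$ from $g$ and draws the other keys uniformly and independently. The *answer* to a probe is the output after its last letter.

The next lemma allows the algorithm to have read some text before the probe. We need this for Theorem 9.

**Lemma 7.** *Let $g$ be uniform. Let $R$ be a random variable that is independent of $g$ and includes the coins of an algorithm with space $S$. Let $A$ be a function of $(R,g)$ consisting of a state of the algorithm and a bit $\mathrm{ok}$. Assume that $R$ determines the text position of this state, and that:*

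1. *$\Pr[\mathrm{ok}=1]\ge2/3$; and*
2. *for every type, if the algorithm continues from this state on a random probe of that type, then $\Pr[\mathrm{ok}=1\text{ and the answer is wrong}]\le2^{-u}$.*

*Then $S+1>qu/32$.*

*Proof.* Assume for a contradiction that $S+1\le qu/32$.

*Step 1: a band that $A$ says little about.* Let $p_j$ be the conditional probability of the actual value of $g_j$, given $(R,A,g_{<j})$. Put $\iota_j=\log(2^up_j)$ and $\iota_j^+=\max(\iota_j,0)$. By the chain rule,
$$\sum_j\mathbb E[\iota_j]=I(A;g\mid R)\le S+1.$$
Given $(R,A,g_{<j})$, the expectation of $\iota_j^+-\iota_j$ is an average of $2^u$ terms. Each term is $0$ or has the form $x\log\frac1x$ with $0<x\le1$, so it is at most $1$. Since $q\le u/32$, we obtain
$$\sum_j\mathbb E[\iota_j^+]\le S+1+q^2\le qu/16.$$
Some band $J$ therefore satisfies $\sum_{j\in J}\mathbb E[\iota_j^+]\le u/16$. Let $b$ be its last index, and define the event
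$$\mathcal G=\Big\{\mathrm{ok}=1\ \text{ and }\ \sum_{j\in J}\iota_j^+\le u/4\Big\}.$$
This event is determined by $(R,A,g_{\le b})$. By Markov's inequality, $\Pr[\mathcal G]\ge2/3-1/4=5/12$.

Let $M$ consist of the indicator of $\mathcal G$ and the state reached from $A$ after reading $Z_b(g)$. Then $H(M)\le S+1$.

*Step 2: two experiments.* Fix $j\in J$ and $e\in\{0,1\}$. In experiment $e$, we draw a fresh sequence $g'$ from the conditional distribution of $g$ given $(R,A,g_{<j+e})$. We then continue the algorithm from the state in $M$ on the string $P(g')[\ell_j+1..m]$.

The pair $(R,g')$ has the same distribution as $(R,g)$ and yields the same value of $A$. The experiment is thus a run of the algorithm for the pattern $P(g')$ on the probe $T(g,g',j)$.

Given $(R,g')$, the keys $g_{<j+e}$ are copied from $g'$. The keys $g_{j+e},\dots,g_b$ take their values with probability $\prod_{i=j+e}^bp_i$. In a random probe of type $(j,e)$, they would be uniform instead. The ratio of the two probabilities is
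$$\prod_{i=j+e}^b2^{\iota_i},$$
which is at most $2^{u/4}$ on $\mathcal G$. Assumption 2 now gives, in both experiments,
$$\Pr[\mathcal G\text{ holds and the answer is wrong}]\le2^{-3u/4}.\tag{3}$$

Let $E$ be the event that $\mathcal G$ holds and the answer is "yes". In experiment 1, the correct answer is always "yes". By (3),
$$\Pr\nolimits_1[E]\ge5/12-2^{-3u/4}\ge1/3.$$
In experiment 0, the correct answer is "yes" only if $g'_j=g_j$. Given $(R,g)$, this has probability $p_j$, and $p_j\le2^{-3u/4}$ on $\mathcal G$. Together with (3), this gives
$$\Pr\nolimits_0[E]\le2\cdot2^{-3u/4}.$$

*Step 3: $M$ remembers the whole band.* Let $\mu_e$ be the distribution of $(R,A,g_{<j},M,g')$ in experiment $e$. The event $E$ is determined by this tuple.

Condition on $(R,A,g_{<j})$. Under $\mu_1$, the pair $(M,g'_j)$ is distributed as $(M,g_j)$. Under $\mu_0$, it has the same marginals and independent components. Under both, the keys $g'_{>j}$ are drawn from the same conditional distribution given $(R,A,g'_{\le j})$. Hence
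$$D(\mu_1\Vert\mu_0)=I(M;g_j\mid R,A,g_{<j}).$$
By (1) and $u\ge32$, this quantity is at least $\frac13(\frac{3u}4-1)-1\ge u/5$. Summing over $j\in J$ with the chain rule, we get
$$S+1\ge H(M)\ge\sum_{j\in J}I(M;g_j\mid R,A,g_{<j})\ge qu/5,$$
a contradiction. ∎

**Main Result.** We apply the lemma to both kinds of guarantee.

**Theorem 8.** *For $2^{-\sqrt m}\le\delta\le1/3$, every streaming pattern matching algorithm with error $\delta$ uses $\Omega(\log m+\sqrt{\log m}\,\log\frac1\delta)$ bits. This holds for binary texts of length at most $2m$.*

*Proof.* The first term is folklore. Take $P=0^m$. Alice runs the algorithm on $1^{m-x}0^x$ and sends its state to Bob, who continues on $0^{m-y}$. The text ends with $P$ if and only if $x\ge y$, so Theorem 1 applies.

For the second term, let $u=\lfloor\log\frac1\delta\rfloor$. If $u<32q$, this term is $\mathcal O(\log m)$ and we are done. Otherwise, apply Lemma 7 with $R$ the coins, $A$ the state after preprocessing $P(g)$, and $\mathrm{ok}=1$. ∎

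**Theorem 9.** *For $m^2\le n\le2^{\sqrt m}$, every algorithm that is globally correct on binary texts of length at most $n$ uses $\Omega(\sqrt{\log m}\,\log n)$ bits.*

*Proof.* Let $N=\lfloor n/(2m)\rfloor$ and $u=\lfloor\log(N/q^2)\rfloor$. Then $u=\Theta(\log n)$ and $32q\le u\le\sqrt m$.

Take the pattern $P(g)$ for a uniform $g$. Let the text be the concatenation of $N$ independent random probes, each with a type chosen uniformly from the $2q^2$ types. Every probe has length at least $m$, so its correct answer does not depend on the preceding text.

Choose $\tau$ uniformly from $[1,N]$. Let $R$ consist of the coins, $\tau$, and the types and fresh keys of the first $\tau-1$ probes. Let $A$ consist of the state after these probes and a bit $\mathrm{ok}$ saying that all of them were answered correctly. Global correctness gives $\Pr[\mathrm{ok}=1]\ge2/3$.

The events "probe $i$ is the first one answered wrongly" are disjoint, and their total probability is at most $1/3$. So the probability that $\mathrm{ok}=1$ and probe $\tau$ is answered wrongly is at most $1/(3N)$. The type of probe $\tau$ is uniform and independent of $(R,g)$. Conditioned on any one type, this probability is therefore at most $2q^2/(3N)\le2^{-u}$. Lemma 7 yields $S=\Omega(qu)$. ∎

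## 6 Related Work

The algorithms of [2, 4, 14] filter candidate occurrences through pattern prefixes of growing length, using Karp–Rabin fingerprints [10]. Our marks play the role of that cascade. The difference is that our levels are delimited by anchors, so neither their lengths nor the positions of candidates are stored. The one-way sketching version of the problem was studied by Bar-Yossef et al. [1].

Minimizers are due to Schleimer et al. [17] and Roberts et al. [15]. Our split of the pattern at its first sampled position resembles that of [5]. Cutting a string by a local rule and renaming the pieces recursively is the method of locally consistent parsing [11, 16] and recompression [9]. Treating the boundary of the pattern separately at each level is also standard there. These methods give distinct names to distinct pieces, which takes logarithmically many bits per name. What we add is the use of short, colliding names: the marks keep the algorithm from missing occurrences despite collisions, and Lemma 4 bounds all the counters together. Lemma 2 is a variant of the usual polynomial fingerprint of a multiset.

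Step 3 of Lemma 7 follows the analysis of augmented indexing [12], in the small-error form developed by Jayram and Woodruff [8]. That result does not apply directly, because our algorithm has already seen the pattern when the text arrives. Steps 1 and 2 remove this advantage. The nested words are due to Zimin [18]. Clifford et al. [13] give streaming space lower bounds for other notions of matching, and Golan and Porat [7] study the problem with many patterns.

## 7 Discussion: Limitations and Future Work

We have not determined the exact space needed for global correctness. For $n=m^2$, it lies between $\Omega(\log^{3/2}m)$ and $\mathcal O(\log^2m)$ bits. Theorem 6 improves on the earlier algorithms when $\log\frac1\delta=o(\log m)$, and only matches them for polynomially small $\delta$. Our lower bound examines the memory at two moments, and balancing them produces the square root.

For constant error, a factor of $\log\log m$ separates Theorems 6 and 8. It has two sources: the union bound over the levels, and the primes needed to distinguish long runs. We do not know whether $\mathcal O(\log m)$ bits suffice.

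Finally, our algorithm preprocesses the pattern offline and spends polylogarithmic time per letter, whereas that of [2] works in real time. It would be interesting to combine constant time per letter with the space bound of Theorem 6.
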